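# The mass gap of the two-dimensional matrix $\Phi^4$ theory in the 't Hooft regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Applications of the 't Hooft limit assume that the masses of a matrix field theory stay away from zero as the matrix size $N$ grows. This article proves that they do in the renormalized quartic Hermitian matrix field theory in two dimensions, for all 't Hooft couplings $\lambda$ below a threshold that does not depend on $N$. We obtain exponential decay of correlations and a Brascamp–Lieb inequality, uniformly in $N$, the volume and the ultraviolet cutoff. Every continuum infinite-volume limit has a unique vacuum and a mass gap $1+O(\lambda)$, with an absolute constant in the error term. The proof uses a count of Wick pairings to sum the perturbation series up to an order proportional to $N$, and turns this into a lower bound for the Witten Laplacian of a non-convex action.

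## 1. Introduction

When the field of a quantum field theory is an $N\times N$ matrix, a suitable scaling of the coupling sorts the Feynman diagrams by genus, and the planar diagrams dominate as $N\to\infty$. This was discovered by 't Hooft [18]. Most physical applications use one more hypothesis, namely that masses remain of order one in the limit; see, for example, Witten [28]. This hypothesis does not follow from the $1/N$ expansion. The expansion describes correlations at a fixed distance as $N\to\infty$, whereas a mass is read off at fixed $N$ as the distance tends to infinity. A term smaller than every power of $1/N$ could decide the answer.

The simplest matrix field theory that needs renormalization is the quartic model in two dimensions, which we now define. Let $\varepsilon=2^{-J}$ for an integer $J\ge0$, let $L\ge2$ be an even integer, and let $\Lambda=\varepsilon\mathbb Z^2/L\mathbb Z^2$. For $X\subseteq\Lambda$, the symbol $\int_X$ means $\varepsilon^2\sum_{x\in X}$, and $\int$ means $\int_\Lambda$. An edge is a pair $e=(x,y)$ with $y=x+(\varepsilon,0)$ or $y=x+(0,\varepsilon)$. We put $\nabla_ef=(f(y)-f(x))/\varepsilon$, and define the Laplacian by $\int f(-\Delta g)=\varepsilon^2\sum_e\nabla_ef\,\nabla_eg$. Let $C(x-y)$ be the kernel of $(1-\Delta)^{-1}$, and let $c=C(0)$.

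Let $H_N$ be the space of $N\times N$ Hermitian matrices, and let $\operatorname{tr}=N^{-1}\operatorname{Tr}$. The configuration space $\mathcal H$ consists of all maps $\Lambda\to H_N$, with inner product $(f,g)=\int\operatorname{tr}(fg)$ and norm $\|f\|$. For a 't Hooft coupling $\lambda\ge0$, define
$$
S(\Phi)=\frac12(\Phi,(1-\Delta)\Phi)+\lambda\int\Big(\frac14\operatorname{tr}\Phi^4-c\operatorname{tr}\Phi^2-\frac c2(\operatorname{tr}\Phi)^2\Big).
$$
Let $\mu$ be the probability measure on $\mathcal H$ with density proportional to $e^{-N^2S}$, and let $\langle\cdot\rangle$ denote its expectation. The terms containing $c$ come from Wick ordering $\operatorname{tr}\Phi^4$. Since $c$ diverges as $\varepsilon\to0$, they destroy convexity: the Hessian of $S$ at the origin has the eigenvalue $1-3\lambda c$.

For a fixed number of components, the mass gap at small coupling goes back to the cluster expansion of Glimm, Jaffe and Spencer [13]. Newer approaches use correlation inequalities for scalar fields [2] or stochastic quantization [10, 11]. The results in these papers are for a fixed number of components. In our model the interaction in a unit square has size $N^2\lambda$, so a direct perturbative treatment gives a threshold that shrinks to zero as $N$ grows.

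Estimates that are uniform in $N$ are known in other settings. For $O(N)$ vector models, whose limiting field is Gaussian, see Kupiainen [20] and the works [9, 25, 27]. Rivasseau [24] treated the quartic matrix integral in dimension zero. For lattice gauge theories, Shen, Zhu and Zhu [26] and Nissim [22] proved a mass gap in a range of couplings independent of $N$. Their arguments use positive Bakry–Émery curvature at a fixed lattice spacing. At $N=\infty$, 't Hooft [19] studied the convergence of the planar series, and Chandra, Hairer and Peev [4] constructed local solutions of the free $\Phi^4_3$ stochastic quantization equation. To our knowledge, a mass gap that is uniform in $N$ has not been proved for any matrix field theory that requires renormalization.

The goal of this paper is to prove such a gap for the model above. We show that if $\lambda$ is below an absolute constant, then
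$$
m_N=1+O(\lambda)\quad\text{uniformly in }N,
$$
where $m_N$ is the mass gap of any continuum infinite-volume limit.

Our count of Wick pairings in Section 5 adapts an induction from the method of Chatterjee [5] and of Chatterjee and Jafarov [6] for lattice gauge theory. They close the loop equations on products of traces and solve them as sums over trajectories of strings. Splittings are controlled by a Catalan convolution, and each merger costs $N^{-2}$ times a power of the length. This gives a radius of convergence independent of $N$. (The merger term at finite $N$ is also the central issue in [3].)

Our proof has two main steps. First, we count Wick pairings of words whose length is proportional to $N$. This shows that the tree expansion of Parisi and Wu [23], stopped at an order proportional to $N$, solves the Langevin equation up to an exponentially small error. Second, we use this approximate solution to estimate the Hessian of $S$. That estimate loses a factor $\sqrt N$, so an expansion to a fixed order would not suffice. The approximation remains valid when $\mu$ is tilted by a density, at a cost proportional to the Fisher information. This is enough to bound the Witten Laplacian from below.

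Several other ingredients are borrowed. Subtracting explicit Gaussian polynomials from the solution is due to Da Prato and Debussche [8], and our weighted energy estimate follows the pattern of [14, 21]. The comparison with a tilted dynamics is in the spirit of the transport-information inequalities of [15]. The covariance representation is that of Helffer and Sjöstrand [17], and Helffer [16] used its kinetic term to compensate for non-convexity. The exponential weights are those of Combes and Thomas [7].

Section 2 defines the strings and trees that appear in the proof. The main result is stated in Section 3.

## 2. Strings and trees

Write $DF$ for the gradient of a function $F$ on $\mathcal H$, and identify scalars with multiples of the identity matrix. Then
$$
DS=(1-\Delta)\Phi+\lambda\,{:}\Phi^3{:}\,,\qquad D^2S(v,v)=(v,(1-\Delta)v)+\lambda\int\Theta_\Phi(v),
$$
where
$$
{:}X^3{:}=X^3-2cX-c\operatorname{tr}X,\qquad
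\Theta_X(v)=2\operatorname{tr}\big((X^2-c)v^2\big)+\operatorname{tr}(XvXv)-c(\operatorname{tr}v)^2 .
$$
Let $P_t\ge 0$ be the kernel of $e^{-t(1-\Delta)}$, and let $C_t=P_{|t|}*C$. Let $W$ be a two-sided standard Brownian motion in $\mathcal H$, and put
$$
Z(t)=\frac{\sqrt2}{N}\int_{-\infty}^te^{-(t-t')(1-\Delta)}\,dW(t').
$$
This is a stationary centered Gaussian process with
$$
\mathbb E\,Z_{ij}(t,x)Z_{kl}(t',y)=N^{-1}\delta_{il}\delta_{jk}\,C_{t-t'}(x-y).\tag{2.1}
$$

A *letter* is a labeled copy of $Z$ evaluated at a space-time point. A *loop* is a word in such letters. A *loop sequence* $s=(l_1,\dots,l_r)$ is a list of loops, from which empty words are always erased. Its length is the total number of letters. Write $l_1=au$, where $a$ is the first letter. There are two operations, each of which pairs $a$ with another letter $a'$.

**Splitting:** If $u=u'a'u''$, replace $l_1$ by the two loops $u'$ and $u''$.

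**Merger:** If $l_i=u'a'u''$ for some $i\ge2$, replace $l_1$ by $uu''u'$ and delete $l_i$.

A *trajectory* is a succession of operations that ends at the empty sequence. Trajectories starting at $s$ correspond bijectively to pairings $\pi$ of the letters of $s$. Let $k(\pi)$ be the number of mergers in the trajectory of $\pi$.

The role of the deformations of [6] is played by trees. A *tree* is either the leaf $\bullet$ or an ordered triple $[\tau_1,\tau_2,\tau_3]$ of trees. Its size $|\tau|$ is the number of its vertices that are not leaves, so it has $2|\tau|+1$ leaves. Define $\Phi_\bullet=Z$ and
$$
\Phi_{[\tau_1,\tau_2,\tau_3]}(t)=-\int_{-\infty}^te^{-(t-t')(1-\Delta)}(\Phi_{\tau_1}\Phi_{\tau_2}\Phi_{\tau_3})^\diamond(t')\,dt'.\tag{2.2}
$$
Here $\diamond$ means that the factors coming from leaves are Wick ordered among themselves, entry by entry. Explicitly, if $Y$ does not come from a leaf, then
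$$
(ZZ)^\diamond=Z^2-c,\qquad (ZZY)^\diamond=(Z^2-c)Y,\qquad (YZZ)^\diamond=Y(Z^2-c),
$$
$$
(ZYZ)^\diamond=ZYZ-c\operatorname{tr}Y,\qquad (ZZZ)^\diamond={:}Z^3{:}\,.
$$
Products with at most one leaf are unchanged. On a fixed lattice the integrands in (2.2) are stationary and have moments of all orders, so the integrals converge.

## 3. Main result: The mass gap

An *observable* is a smooth real function $F$ on $\mathcal H$ such that $F$ and $DF$ have polynomial growth. Variances and covariances are taken under $\mu$.

**Theorem 3.1.** *There are absolute constants $K_0\ge1$ and $0<\lambda_0\le1/(2K_0)$ such that the following hold for all $0\le\lambda\le\lambda_0$, all $N\ge1$, and all $\varepsilon$ and $L$. Put $\kappa=1-K_0\lambda$.*

*(i) For every observable $F$,*
$$
\operatorname{Var}(F)\le\frac1{\kappa N^2}\big\langle(DF,(1-\Delta)^{-1}DF)\big\rangle .
$$

*(ii) Let $F$ and $G$ be observables that depend on two sets of sites whose first coordinates are at distance at least $t$ in $\mathbb R/L\mathbb Z$. Let $\theta\ge0$ be such that $\theta_\varepsilon:=(2/\varepsilon)\sinh(\theta\varepsilon/2)$ satisfies $\theta_\varepsilon^2<\kappa$. Then*
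$$
|\operatorname{Cov}(F,G)|\le\frac{e^{-\theta t}}{N^2(\kappa-\theta_\varepsilon^2)}\,\langle\|DF\|^2\rangle^{1/2}\langle\|DG\|^2\rangle^{1/2}.
$$

*(iii) For every $f\in\mathcal H$,*
$$
\operatorname{Var}\big((\Phi,f)\big)\ge\frac{(f,(1-\Delta)^{-1}f)}{(1+K_0\lambda)N^2}.
$$

For example, let $F=\operatorname{tr}\varphi(\int f\Phi)$, with $f$ real valued and $\varphi$ smooth and Lipschitz. Then $\|DF\|\le\|\varphi'\|_\infty\|f\|_{L^2}$. Connected correlations of such single-trace observables are therefore of order $N^{-2}e^{-\theta t}$, simultaneously for all $N$ and $t$. Part (i) also shows that the Langevin dynamics of $\mu$ has spectral gap at least $\kappa$.

Identify $\Lambda$ with $\varepsilon\mathbb Z^2\cap[-L/2,L/2)^2$, and regard $\Phi$ as the $H_N$-valued distribution $f\mapsto(\Phi,f)$ on $\mathbb R^2$.

**Corollary 3.2.** *Fix $N\ge1$ and $0\le\lambda\le\lambda_0$. The measures $\mu$ form a tight family on tempered distributions. Every limit point as $\varepsilon\to0$ and $L\to\infty$ is translation invariant and reflection positive. Its Osterwalder–Schrader Hamiltonian has a unique ground state, and its spectral gap $m_N$ satisfies*
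$$
1-K_0\lambda\le m_N^2\le\frac{1+K_0\lambda}{1-K_0\lambda}.
$$

The Hamiltonian acts on the full Hilbert space, so the lower bound covers all $U(N)$ sectors. The corollary applies to every limit point; uniqueness of the limit point is not claimed.

In the proofs, $K$ denotes an absolute constant whose value may change from line to line. It never depends on $N$, $\varepsilon$, $L$ or $\lambda$. We assume throughout that $\lambda\le1$.

## 4. Preliminary lemmas

For a function $\varphi$ on $\Lambda$, let $\|\varphi\|_*=\|\varphi\|_{L^1}+\|\varphi\|_{L^{16/15}}$.

**Lemma 4.1.** *We have $\int_0^\infty\|P_t\|_*\,dt\le K$. Moreover, for $0\le i\le3$, any times $t_a$ and any sites $y_a$,*
$$
\int|\varphi(x)|\prod_{a=1}^iC_{t_a}(x-y_a)\,dx\le K\|\varphi\|_* .
$$

*Proof.* The eigenvalue of $-\Delta$ at a frequency $\xi\in(2\pi/L)\mathbb Z^2\cap[-\pi/\varepsilon,\pi/\varepsilon)^2$ is at least $4|\xi|^2/\pi^2$. By Plancherel's identity, $\|P_t\|_{L^2}^2\le Ke^{-2t}(1+t^{-1})$. Also $\|P_t\|_{L^1}=e^{-t}$, and the first claim follows by interpolation.

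By the Hausdorff–Young inequality, $\|C\|_{L^p}\le K$ for $p=16,32,48$. Since $\|C_t\|_{L^p}\le\|C\|_{L^p}$, the second claim follows from Hölder's inequality. ∎

For a matrix $X$, put $|X|_p=(\operatorname{tr}(X^*X)^{p/2})^{1/p}$ and $|X|=|X|_2$. These norms increase with $p$ and satisfy Hölder's inequality, and
$$
\|X\|_{\rm op}\le\sqrt N\,|X|.\tag{4.1}
$$
Partition $\Lambda$ into half-open unit squares $Q$ with integer corners. Write $e\subset Q$ if both endpoints of $e$ lie in $Q$, and define
$$
\|v\|_Q^2=\int_Q|v|^2,\qquad \|\nabla v\|_Q^2=\varepsilon^2\sum_{e\subset Q}|\nabla_ev|^2,\qquad \|v\|_{1,Q}^2=\|v\|_Q^2+\|\nabla v\|_Q^2 .
$$

**Lemma 4.2.** *For every $v\in\mathcal H$, we have $\big(\int_Q|v|^4\big)^{1/2}\le K\|v\|_Q\|v\|_{1,Q}$.*

*Proof.* Let $f=|v|$. On each row of $Q$, the maximum of $f^2$ is at most its average plus its total variation. The same is true on each column. Multiplying the two bounds and summing over $Q$ gives
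$$
\int_Qf^4\le\Big(\int_Qf^2+\varepsilon^2\sum_{e\subset Q}|\nabla_e(f^2)|\Big)^2 .
$$
Now use $|\nabla_ef|\le|\nabla_ev|$ and the Cauchy–Schwarz inequality. ∎

Let $E$ be a finite-dimensional normed space. For $F:Q\to E$ and $B:Q\to E^*$, define
$$
I_0(F)=\int_Q\|F\|,\qquad I_1(F)=I_0(F)+\varepsilon^2\sum_{e\subset Q}\|\nabla_eF\|,\qquad [B]_Q=\max_q\ell(q)^{1/4}\|B_q\| .
$$
The maximum is over the dyadic subsquares $q$ of $Q$ with side $\ell(q)\ge\varepsilon$, and $B_q$ is the average of $B$ over $q$.

**Lemma 4.3.** *With this notation,*
$$
\Big|\int_QB(F)\Big|\le K[B]_Q\,I_0(F)^{3/4}I_1(F)^{1/4}\le K[B]_Q\,I_0(F)^{1/2}I_1(F)^{1/2}.
$$

*Proof.* Let $E_k$ denote averaging over dyadic squares of side $2^{-k}$, so that $E_J$ is the identity. Then
$$
\int_QB(F)=\int_Q(E_0B)(F)+\sum_{k=1}^J\int_Q(E_kB)(F-E_{k-1}F).
$$
Join any two sites of a dyadic square by a horizontal and a vertical segment. If the square has $n$ sites on a side, each edge is used by at most $n^3$ ordered pairs. This gives $I_0(F-E_{k-1}F)\le K2^{-k}I_1(F)$. The same quantity is also at most $2I_0(F)$.

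Finally, $\|E_kB\|\le2^{k/4}[B]_Q$, and $\sum_{k\ge0}2^{k/4}\min(\alpha,2^{-k}\beta)\le K\alpha^{3/4}\beta^{1/4}$ for all $\alpha,\beta\ge0$. This proves the first inequality. The second holds because $I_0\le I_1$. ∎

We will use Lemma 4.3 in two cases. In the first, $E$ is the space of matrices with the norm $|\cdot|_1$, and $B(F)=\operatorname{tr}(BF)$. In the second, $E$ is the space of linear operators on the Hilbert space of matrices, with the trace norm and the trace pairing. In both cases the norm on $E^*$ is the operator norm. In the second case, the rank-one operator $v\otimes v$ has norm $|v|^2$.

## 5. The master loop equation

For a loop sequence $s=(l_1,\dots,l_r)$, let $\phi(s)=\mathbb E\prod_i\operatorname{tr}l_i$. Let $C(a,a')$ be the value of $C_{t-t'}(x-y)$ for two letters located at $(t,x)$ and $(t',y)$. Gaussian integration by parts in the first letter, together with (2.1), gives the master loop equation
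$$
\phi(s)=\sum_{\text{split }s}C(a,a')\,\phi(s')+\frac1{N^2}\sum_{\text{merge }s}C(a,a')\,\phi(s'),
$$
where $s'$ is the result of the operation. Iterating it, we obtain
$$
\phi(s)=\sum_\pi N^{-2k(\pi)}\prod_{\{a,a'\}\in\pi}C(a,a').\tag{5.1}
$$
This is Wick's formula, in which the sum over the matrix indices for each pairing $\pi$ has been evaluated as $N^{-2k(\pi)}$. If disjoint groups of letters are Wick ordered entry by entry, the only change in (5.1) is that pairings with a pair inside a group are omitted.

The goal of this section is the following bound, which has no exponential dependence on $N$ as long as the length is at most $N$.

**Theorem 5.1.** *Let $s$ have length $m\ge2$. The number of trajectories that start at $s$ and have $k$ mergers is at most $6^mm^{2k}$. Consequently,*
$$
\sum_\pi N^{-2k(\pi)}\le12^m\max(1,m/N)^m .
$$

The proof adapts the induction of [6, Section 7]. In place of the Catalan numbers, we use the decreasing weights
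$$
w(a)=\frac1{(a+1)^2}+\frac1m,\qquad a\ge0 .
$$
The constant term $1/m$ limits the cost of a merger to $m^2$.

**Lemma 5.2.** *For $1\le n,n'\le m$,*
$$
\sum_{a+b=n-2}w(a)w(b)\le30\,w(n),\qquad w(n+n'-2)\le4m\,w(n)w(n').
$$

*Proof.* The first sum is empty if $n=1$. If $n\ge2$, one of $a+1$ and $b+1$ is at least $n/2$. So the sum is at most
$$
\frac{8\zeta(2)}{n^2}+\frac{2\zeta(2)}m+\frac n{m^2}\le\frac{30}{(n+1)^2}+\frac5m .
$$
For the second claim, assume that $n\ge n'$. Then $w(n+n'-2)\le w(n-1)\le4w(n)$, and $mw(n')\ge1$. ∎

*Proof of Theorem 5.1.* The number of trajectories depends only on $k$ and the lengths of the loops. Call it $T_k(m_1,\dots,m_r)$, where zero entries are ignored and $T_{-1}=0$. If all entries are positive, the first operation gives
$$
T_k(m_1,\dots,m_r)=\sum_{a+b=m_1-2}T_k(a,b,m_2,\dots,m_r)+\sum_{i=2}^rm_i\,T_{k-1}(m_1+m_i-2,m_2,\dots,\widehat{m_i},\dots,m_r).
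$$
We prove by induction on $m'=\sum_im_i\le m$ that
$$
T_k(m_1,\dots,m_r)\le6^{m'}m^{2k}\prod_iw(m_i).\tag{5.2}
$$
This holds for $m'=0$. Since $w(0)\ge1$, inserting zero entries preserves it, so we may assume that all entries are positive. By Lemma 5.2 and the induction hypothesis, the splitting terms contribute at most $30/36$ times the right side of (5.2). The merger terms contribute at most $4/36$ times the right side, because $\sum_im_i\le m$. This proves (5.2).

Since $w(a)\le1$ for $a\ge1$, the first claim follows. For the second, sum over $0\le k\le m/2$. ∎

## 6. Series expansion

Let $n=\lfloor N/288\rfloor$, and define the truncated expansion
$$
A=\sum_{|\tau|\le n}\lambda^{|\tau|}\Phi_\tau .
$$
Taking the adjoint of $\Phi_\tau$ reflects the tree, so $A$ is Hermitian. The definition of $\diamond$ shows that
$$
{:}A^3{:}=\sum_{|\tau_1|,|\tau_2|,|\tau_3|\le n}\lambda^{|\tau_1|+|\tau_2|+|\tau_3|}(\Phi_{\tau_1}\Phi_{\tau_2}\Phi_{\tau_3})^\diamond .
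$$
Therefore, by (2.2),
$$
R:=(\partial_t+1-\Delta)(A-Z)+\lambda\,{:}A^3{:}\;=\sum_{j=n}^{3n}\lambda^{j+1}\sum_{\substack{|\tau_1|,|\tau_2|,|\tau_3|\le n\\|\tau_1|+|\tau_2|+|\tau_3|=j}}(\Phi_{\tau_1}\Phi_{\tau_2}\Phi_{\tau_3})^\diamond .\tag{6.1}
$$
Let $\mathbb A$ be the operator-valued field $v\mapsto AvA-c\operatorname{tr}v$, and put
$$
b_Q=[A]_Q+[A^2-c]_Q+[\mathbb A]_Q,\qquad r_Q=[R]_Q .
$$
These are stationary processes in time. This section proves the following estimate.

**Theorem 6.1.** *There is an absolute constant $M\ge1$ such that, for all $\lambda$ below an absolute constant,*
$$
\mathbb E\,r_Q^2+\mathbb E\big(b_Q^8\,1_{\{b_Q>M\}}\big)\le\frac KN .
$$
*In particular, $\mathbb E\,b_Q^8\le K$.*

A *term of order $j$* is either a matrix field $(\Phi_{\tau_1}\cdots\Phi_{\tau_r})^\diamond$ with $r\in\{1,2,3\}$, or an operator field $v\mapsto(\Phi_{\tau_1}v\Phi_{\tau_2})^\diamond$ with $r=2$. In each case we require $\sum_i|\tau_i|=j$.

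An *object of order $j$* is a sum of distinct terms of order $j$, all of the same one of these four kinds. A list of $r$ trees of total size $j$ is determined by recording which of its $3j+r$ vertices, in depth-first order, are leaves. So an object has at most $8^{j+1}$ terms.

**Lemma 6.2.** *There is an absolute constant $K_1\ge1$ such that, for every object $X$ of order $j$ and every integer $p\ge12$,*
$$
\big(\mathbb E\,[X]_Q^{2p}\big)^{1/2p}\le N^{1/p}K_1^{j+1}\max\Big(1,\frac{6p(j+1)}N\Big)^{3(j+1)} .
$$

*Proof.* By Minkowski's inequality it suffices to treat one term. Fix a dyadic square $q$ of side $\ell$, and use
$$
\|X_q\|_{\rm op}^{2p}\le\operatorname{Tr}(X_qX_q^*)^p .
$$
The adjoint of a term is a term of the same kind and order. Unfold (2.2) in each of the $2p$ factors. This produces an integral over the following variables.

- There are $2p$ roots, at the given time. Each is integrated in space against $\ell^{-2}1_q$.
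- There are $2pj$ further vertices. A vertex at $(t,x)$ whose parent is at $(t',x')$ is integrated over $t<t'$ and $x$ against $P_{t'-t}(x'-x)$.

Each leaf contributes a letter located at its parent, and letters with the same parent are Wick ordered. There are $m=2p(2j+r)\le6p(j+1)$ letters in all.

For a matrix term, the integrand is, up to sign, $N$ times one normalized trace. For an operator term it is $N^2$ times a product of two normalized traces, because the operator $v\mapsto UvV$ has trace $\operatorname{Tr}U\operatorname{Tr}V$. In both cases we apply (5.1). Only pairings that join letters at different vertices remain.

Fix such a pairing. Integrate out the vertices one at a time, children before parents, and bound each integral uniformly in the remaining variables. When a vertex is integrated, it occurs only in its own kernel and in at most three covariance factors. By Lemma 4.1, a non-root vertex contributes at most $K$. A root contributes at most $K\|\ell^{-2}1_q\|_*\le K\ell^{-1/8}$.

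Summing over pairings by Theorem 5.1, we get
$$
\mathbb E\|X_q\|_{\rm op}^{2p}\le N^2K^{2p(j+1)}\ell^{-p/4}\max(1,m/N)^m .
$$
Multiply by $\ell^{p/2}$ and sum over $q$. There are $4^k$ squares of side $2^{-k}$, and $\sum_k4^k2^{-kp/4}\le2$ for $p\ge12$. The lemma follows. ∎

*Proof of Theorem 6.1.* Assume that $eK_1\lambda\le1/2$, and let $M=6eK_1$. Each of $A$, $A^2-c$ and $\mathbb A$ has the form $\sum_{j=0}^{2n}\lambda^jX_j$, where $X_j$ is an object of order $j$ or zero. Similarly, $R=\sum_{j=n}^{3n}\lambda^{j+1}X_j$ by (6.1).

If $N<288$, then $n=0$. Lemma 6.2 with $p=12$ bounds $\mathbb E\,r_Q^2$ and $\mathbb E\,b_Q^8$ by an absolute constant, which is enough in this case.

Let $N\ge288$ and $j\le3n$. Then $72(j+1)\le N$, so Lemma 6.2 with $p=12$ gives
$$
(\mathbb E\,b_Q^{24})^{1/24}\le KN^{1/12},\qquad(\mathbb E\,r_Q^2)^{1/2}\le N^{1/12}2^{-n}.
$$
Next take $p=\lfloor N/(6j+6)\rfloor\ge12$. Then $2p(j+1)\ge N/6$, and Markov's inequality gives
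$$
\mathbb P\big([X_j]_Q>(eK_1)^{j+1}\big)\le N^2e^{-N/6}.
$$
If none of these events occurs for the objects in $A$, $A^2-c$ and $\mathbb A$, then $b_Q\le M$. Hence $\mathbb P(b_Q>M)\le N^3e^{-N/6}$. By the Cauchy–Schwarz inequality, $\mathbb E(b_Q^81_{\{b_Q>M\}})\le KN^3e^{-N/12}$. Both quantities in the theorem are therefore exponentially small in $N$. ∎

## 7. Stability under tilting

Define the Dirichlet form $\mathcal E(F)=N^{-2}\langle\|DF\|^2\rangle$. Call a function $g$ on $\mathcal H$ a *tilt* if it is smooth, strictly positive, constant outside a compact set, and satisfies $\langle g^2\rangle=1$.

Given a tilt $g$, let $\Phi(0)$ have law $g^2\mu$ and be independent of $W$. For $t\ge0$, solve
$$
d\Phi=\big(-DS(\Phi)+h(\Phi)\big)\,dt+\frac{\sqrt2}N\,dW,\qquad h=\frac{2\,Dg}{N^2g}.
$$
This is the finite-dimensional Langevin equation of $g^2\mu$, and its potential is smooth and confining. So the solution is global, and $\Phi(t)$ has law $g^2\mu$ for all $t\ge 0$. In particular,
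$$
\mathbb E\|h(\Phi(t))\|^2=4N^{-2}\mathcal E(g).\tag{7.1}
$$
The process $A$ is built from $W$ alone, so Theorem 6.1 applies whatever $g$ is. Let $\Psi=\Phi-A$.

**Theorem 7.1.** *For all $\lambda$ below an absolute constant, every tilt $g$ and every unit square $Q_0$,*
$$
\limsup_{T\to\infty}\frac1T\int_0^T\mathbb E\|\Psi(t)\|_{1,Q_0}^2\,dt\le K\Big(\frac1N+\frac{\mathcal E(g)}{N^2}\Big).
$$

*Proof.* The noise cancels in the equation for $\Psi$. By (6.1),
$$
(\partial_t+1-\Delta)\Psi=-\lambda\big({:}(A+\Psi)^3{:}-{:}A^3{:}\big)-R+h .
$$
Fix $x_0\in Q_0$, and let $\rho(x)=e^{-d(x,x_0)/2}$, where $d$ is the $\ell^1$ distance on the torus. Pairing the equation with $\rho\Psi$ gives
$$
\frac12\frac d{dt}\int\rho|\Psi|^2+(\rho\Psi,(1-\Delta)\Psi)+\lambda\int\rho\operatorname{tr}\Psi^4=(\rho\Psi,h)-\sum_Q\mathcal R_Q,\tag{7.2}
$$
where
$$
\mathcal R_Q=\int_Q\rho\,\big(\lambda\Theta_A(\Psi)+3\lambda\operatorname{tr}(A\Psi^3)+\operatorname{tr}(R\Psi)\big).
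$$
Let $\rho_Q=\min_Q\rho$. Then $\rho\le e\rho_Q$ on $Q$, $\sum_Q\rho_Q\le K$, and $\rho_{Q_0}\ge e^{-1}$. For each $Q$, abbreviate
$$
a=\|\Psi\|_Q,\qquad H=\|\Psi\|_{1,Q},\qquad u=\Big(\int_Q\operatorname{tr}\Psi^4\Big)^{1/4}.
$$
Note that $a\le\min(H,u)$.

We first bound the left side of (7.2) from below. Let a bar denote the average over the two endpoints of an edge. Then $\nabla_e(\rho\Psi)=\bar\rho\,\nabla_e\Psi+(\nabla_e\rho)\bar\Psi$ and $|\nabla_e\rho|\le\bar\rho/2$. Also, $\bar\rho$ is at most twice the value of $\rho$ at either endpoint. Therefore
$$
(\rho\Psi,-\Delta\Psi)\ge\varepsilon^2\sum_e\bar\rho\Big(\frac12|\nabla_e\Psi|^2-\frac18|\bar\Psi|^2\Big)\ge\frac12\sum_Q\rho_Q\|\nabla\Psi\|_Q^2-\frac12\int\rho|\Psi|^2 .
$$
Since $\rho\le1$, we have $(\rho\Psi,h)\le\frac14\int\rho|\Psi|^2+\|h\|^2$. Thus (7.2) implies
$$
\frac12\frac d{dt}\int\rho|\Psi|^2+\sum_Q\rho_Q\Big(\frac14H^2+\lambda u^4\Big)\le\|h\|^2+\sum_Q|\mathcal R_Q|.\tag{7.3}
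$$

Next we estimate $\mathcal R_Q$. The integral of $\rho\,\Theta_A(\Psi)$ pairs $2(A^2-c)$ with $\rho\Psi^2$ and $\mathbb A$ with $\rho\,\Psi\otimes\Psi$. The discrete product rule and Hölder's inequality give the following bounds, each up to a factor $K\rho_Q$.

| $F$ | $I_0(F)$ | $I_1(F)$ |
|---|---|---|
| $\rho\Psi$ | $a$ | $H$ |
| $\rho\Psi^2$ and $\rho\,\Psi\otimes\Psi$ | $a^2$ | $aH$ |
| $\rho\Psi^3$ | $au^2$ | $Hu^2$ |

By Lemma 4.3,
$$
|\mathcal R_Q|\le K\rho_Q\big(\lambda b_Q\,a^{3/2}H^{1/2}+\lambda b_Q\,a^{1/2}H^{1/2}u^2+r_QH\big).
$$
We have $Kr_QH\le H^2/16+K'r_Q^2$ for an absolute constant $K'$. The other two terms are treated in two cases.

If $b_Q\le M$, use $a\le H$. Their sum is at most $K\lambda M(H^2+Hu^2)$, and this is at most $H^2/16+\lambda u^4$ when $\lambda$ is below an absolute constant.

If $b_Q>M$, use $a\le u$. Two applications of Young's inequality, with $b_Q\ge1$ and $\lambda\le1$, give
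$$
K\lambda b_Q(u^{3/2}+u^{5/2})H^{1/2}\le\frac{H^2}{16}+K'\lambda\,b_Q^{4/3}(u^2+u^{10/3})\le\frac{H^2}{16}+\lambda u^4+K''b_Q^8 .
$$

Substituting these bounds in (7.3), we obtain
$$
\frac12\frac d{dt}\int\rho|\Psi|^2+\frac1{8e}\|\Psi\|_{1,Q_0}^2\le\|h\|^2+K\sum_Q\rho_Q\big(r_Q^2+b_Q^81_{\{b_Q>M\}}\big).
$$
Integrate over $[0,T]$, take expectations and divide by $T$. The initial term vanishes as $T\to\infty$, because $\mathbb E\|\Psi(0)\|^2<\infty$. Theorem 6.1 and (7.1) complete the proof. ∎

## 8. The Witten Laplacian

Let $v$ be a smooth compactly supported map $\mathcal H\to\mathcal H$. Let $v_\alpha(x)$ be the coordinates of its value at the site $x$, in a basis of $H_N$ that is orthonormal for $\operatorname{tr}$. The quadratic form of the Witten Laplacian on vector fields is
$$
\mathcal A(v,v)=\int\sum_\alpha\mathcal E(v_\alpha(x))\,dx+\langle D^2S(v,v)\rangle .
$$

**Theorem 8.1.** *There is an absolute constant $K_0\ge1$ such that, for all $\lambda$ below an absolute constant and all $v$ as above,*
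$$
\mathcal A(v,v)\ge(1-K_0\lambda)\big\langle(v,(1-\Delta)v)\big\rangle .\tag{8.1}
$$
*Moreover, for every fixed $v\in\mathcal H$,*
$$
\langle D^2S(v,v)\rangle\le(1+K_0\lambda)(v,(1-\Delta)v).\tag{8.2}
$$

Put $\Theta^0_\Psi(v)=2\operatorname{tr}(\Psi^2v^2)+\operatorname{tr}(\Psi v\Psi v)$. Since $|\operatorname{tr}(\Psi v\Psi v)|\le\operatorname{tr}(\Psi^2v^2)$, the inequality (4.1) gives
$$
0\le\Theta^0_\Psi(v)\le3N|\Psi|^2|v|^2.\tag{8.3}
$$

**Lemma 8.2.** *For all $\Psi,v\in\mathcal H$ and every unit square $Q$,*
$$
\Big|\int_Q\big(\Theta_{A+\Psi}(v)-\Theta^0_\Psi(v)\big)\Big|\le\|\nabla v\|_Q^2+K\big(1+b_Q^8+N\|\Psi\|_{1,Q}^2\big)\|v\|_Q^2 .
$$

*Proof.* The integrand equals $\Theta_A(v)+2\operatorname{tr}(AF)$, where $F=\Psi v^2+v\Psi v+v^2\Psi$. Write $\alpha=\|v\|_Q$, $\beta=\|v\|_{1,Q}$ and $H=\|\Psi\|_{1,Q}$.

For $v^2$ and $v\otimes v$, we have $I_0\le\alpha^2$ and $I_1\le K\alpha\beta$. By Lemma 4.3 and the fact that $\alpha\le\beta$,
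$$
\Big|\int_Q\Theta_A(v)\Big|\le Kb_Q\,\alpha^{7/4}\beta^{1/4}\le Kb_Q\,\alpha^{5/4}\beta^{3/4}.
$$
By (4.1), any three matrices satisfy $|X_1X_2X_3|_1\le\sqrt N|X_1||X_2||X_3|$. By Lemma 4.2, the $L^4(Q)$ norms of $|\Psi|$ and $|v|$ are at most $KH$ and $K(\alpha\beta)^{1/2}$. Hölder's inequality and the discrete product rule now give
$$
I_0(F)\le K\sqrt NH\,\alpha^{3/2}\beta^{1/2},\qquad I_1(F)\le K\sqrt NH\,\alpha^{1/2}\beta^{3/2}.
$$
So Lemma 4.3 bounds $|\int_Q\operatorname{tr}(AF)|$ by $Kb_Q\sqrt NH\,\alpha^{5/4}\beta^{3/4}$.

Let $y=b_Q(1+\sqrt NH)$. By Young's inequality,
$$
Ky\,\alpha^{5/4}\beta^{3/4}\le\beta^2+K'y^{8/5}\alpha^2,\qquad y^{8/5}\le b_Q^8+(1+\sqrt NH)^2 .
$$
Since $\beta^2=\|\nabla v\|_Q^2+\alpha^2$, the lemma follows. ∎

Let $U_Q(\Phi)$ be the least number $U\ge0$ such that
$$
\int_Q\Theta_\Phi(v)\ge-\|\nabla v\|_Q^2-U\|v\|_Q^2\quad\text{for all }v\in\mathcal H .
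$$
It is a continuous function of $\Phi$ with values in $[0,3c]$. The next lemma replaces the divergent bound $3c$ by an absolute constant, at the price of a Dirichlet form.

**Lemma 8.3.** *For all $\lambda$ below an absolute constant and every smooth compactly supported $f:\mathcal H\to\mathbb R$,*
$$
\langle U_Qf^2\rangle\le K\big(\langle f^2\rangle+\mathcal E(f)\big).
$$

*Proof.* Let $g$ be a tilt, and let $\Phi(t)$ be the process of Section 7. By Lemma 8.2 and (8.3), at every time,
$$
U_Q(\Phi(t))\le K\big(1+b_Q(t)^8+N\|\Psi(t)\|_{1,Q}^2\big).
$$
The left side has expectation $\langle U_Qg^2\rangle$. Average over time, and apply Theorems 6.1 and 7.1. This gives $\langle U_Qg^2\rangle\le K(1+\mathcal E(g))$.

Now take $g$ proportional to $(f^2+\delta)^{1/2}$, for $\delta>0$. Use $\mathcal E((f^2+\delta)^{1/2})\le\mathcal E(f)$, and let $\delta\to0$. ∎

*Proof of Theorem 8.1.* By the definition of $U_Q$,
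$$
\Big\langle\int\Theta_\Phi(v)\Big\rangle\ge-\langle(v,-\Delta v)\rangle-\sum_Q\int_Q\sum_\alpha\langle U_Q\,v_\alpha(x)^2\rangle\,dx .
$$
Apply Lemma 8.3 to each function $v_\alpha(x)$. Every site belongs to exactly one unit square, so
$$
\Big\langle\int\Theta_\Phi(v)\Big\rangle\ge-K\Big(\langle(v,(1-\Delta)v)\rangle+\int\sum_\alpha\mathcal E(v_\alpha(x))\,dx\Big).
$$
Multiplying by $\lambda$ and substituting in the definition of $\mathcal A$ proves (8.1), provided that $K_0\ge K$ and $K_0\lambda\le1$.

For (8.2), take the tilt $g=1$. The law of $\Psi(t)$ is then invariant under all translations of $\Lambda$, so $\mathbb E|\Psi(t,x)|^2=\mathbb E\|\Psi(t)\|_Q^2$ for all $x$. By Lemma 8.2 and (8.3),
$$
\Big\langle\int_Q\Theta_\Phi(v)\Big\rangle\le\|\nabla v\|_Q^2+K\big(1+\mathbb E\,b_Q^8+N\,\mathbb E\|\Psi(t)\|_{1,Q}^2\big)\|v\|_Q^2 .
$$
Average over $t$, apply Theorems 6.1 and 7.1, and sum over $Q$. This gives (8.2), after increasing $K_0$ if necessary. ∎

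## 9. The mass gap

Fix $\lambda_0\le1/(2K_0)$ so small that Theorem 8.1 applies for $\lambda\le\lambda_0$. Let
$$
\mathcal L=N^{-2}\Delta_{\mathcal H}-(DS,D\,\cdot\,),
$$
where $\Delta_{\mathcal H}$ is the Laplacian of the Euclidean space $\mathcal H$. We use the standard fact that this operator is essentially self-adjoint in $L^2(\mu)$ on $C_c^\infty(\mathcal H)$ [1, Section 3.2]. Its form is $\mathcal E$, and its kernel consists of the constants.

For $u\in C_c^\infty$, we have $D(-\mathcal Lu)=(-\mathcal L+D^2S)Du$. Consequently,
$$
\langle(\mathcal Lu)^2\rangle=N^{-2}\mathcal A(Du,Du).\tag{9.1}
$$

*Proof of Theorem 3.1.* (i) For $u\in C_c^\infty$, integration by parts gives $\operatorname{Cov}(F,-\mathcal Lu)=N^{-2}\langle(DF,Du)\rangle$. By the Cauchy–Schwarz inequality, (8.1) and (9.1),
$$
|\operatorname{Cov}(F,\mathcal Lu)|^2\le\frac1{\kappa N^2}\big\langle(DF,(1-\Delta)^{-1}DF)\big\rangle\,\langle(\mathcal Lu)^2\rangle .
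$$
The functions $\mathcal Lu$ are dense in the mean-zero subspace of $L^2(\mu)$. This proves (i).

(ii) By (i), $-\mathcal L$ has a spectral gap. So there is a function $u$ in its domain with $-\mathcal Lu=G-\langle G\rangle$. Let $v=Du$, so that
$$
\operatorname{Cov}(F,G)=N^{-2}\langle(DF,v)\rangle .
$$
Approximate $u$ in the graph norm by functions $u_k\in C_c^\infty$. By (9.1), $Du_k$ converges to $v$ in the domain of the closure of the form $\mathcal A$. For a smooth compactly supported vector field $\xi$, we have $\mathcal A(Du_k,\xi)=\langle(D(-\mathcal Lu_k),\xi)\rangle$. Integrating by parts and letting $k\to\infty$, we obtain
$$
\mathcal A(v,\xi)=\langle(DG,\xi)\rangle .\tag{9.2}
$$
This identity and (8.1) extend to the whole form domain by continuity.

Let $\omega(x)$ be $\theta$ times the distance from the first coordinate of $x$ to the first coordinates of the sites on which $G$ depends. On a fixed lattice, $\mathcal A$ is a bounded form plus a sum of single-site forms that are bounded below. So multiplication by $e^\omega$ preserves the form domain.

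Put $\psi=e^\omega v$. Only the term containing $\Delta$ is affected by the weight, and a direct computation gives
$$
\mathcal A(e^{-\omega}\psi,e^\omega\psi)=\mathcal A(\psi,\psi)-2\sum_{e=(x,y)}\big(\cosh(\omega(x)-\omega(y))-1\big)\big\langle\operatorname{tr}\psi(x)\psi(y)\big\rangle .
$$
Only horizontal edges contribute, and for these $|\omega(x)-\omega(y)|\le\theta\varepsilon$. Since $2(\cosh\theta\varepsilon-1)=\varepsilon^2\theta_\varepsilon^2$, the inequality (8.1) shows that the right side is at least $(\kappa-\theta_\varepsilon^2)\langle\|\psi\|^2\rangle$.

By (9.2), the left side equals $\langle(DG,\psi)\rangle$, because $\omega$ vanishes wherever $DG$ does not. Hence
$$
\langle\|\psi\|^2\rangle^{1/2}\le(\kappa-\theta_\varepsilon^2)^{-1}\langle\|DG\|^2\rangle^{1/2}.
$$
Since $\omega\ge\theta t$ at every site on which $F$ depends, (ii) follows.

(iii) Assume that $f\ne0$, and let $v=(1-\Delta)^{-1}f$ and $Y=(DS,v)$. Integration by parts gives
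$$
\langle Y\rangle=0,\qquad\langle Y\,(\Phi,f)\rangle=N^{-2}(f,v),\qquad\langle Y^2\rangle=N^{-2}\langle D^2S(v,v)\rangle .
$$
By (8.2), $\langle Y^2\rangle\le(1+K_0\lambda)N^{-2}(f,v)$. The Cauchy–Schwarz inequality now gives (iii). ∎

*Proof of Corollary 3.2.* The field has mean zero, by the symmetry $\Phi\mapsto-\Phi$. Part (i) bounds $\langle(\Phi,f)^2\rangle$ by the square of a fixed Schwartz seminorm of $f$, uniformly in $\varepsilon$ and $L$. This gives tightness. Applying (i) to $(\Phi,f)^2$ bounds the fourth moments, so second moments converge along any convergent subsequence.

A limit point is invariant under dyadic translations, and hence under all translations by the second moment bound. It inherits invariance and positivity under the reflection $x_1\mapsto-x_1$ from the nearest-neighbor lattice measures.

These properties are what the Osterwalder–Schrader construction requires [12, Section 6.1]. It gives a Hilbert space, a vacuum $\Omega$ and a self-adjoint operator $\mathsf H\ge0$, with $\mathsf H\Omega=0$. A square integrable function $F$ of the field in $\{x_1>0\}$ defines a vector $\hat F$. The inner product of $\hat F$ with $e^{-t\mathsf H}\hat F$ is the expectation of the reflection of $\bar F$ times the translate of $F$ by $t$.

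Let $F$ be a linear combination of functions $e^{i(\Phi,f)}$, with $f$ smooth and compactly supported in $\{x_1>0\}$. Such functions give a dense set of vectors. They are bounded and continuous, and their gradients are bounded uniformly in $\varepsilon$ and $L$. So (ii) passes to the limit, and shows that
$$
(\hat F,e^{-t\mathsf H}\hat F)-|(\Omega,\hat F)|^2\le C_{F,\theta}\,e^{-\theta t}
$$
whenever $\theta^2<\kappa$. By the spectral theorem, the spectrum of $\mathsf H$ on $\Omega^\perp$ lies in $[\sqrt\kappa,\infty)$. This proves uniqueness of the ground state and the lower bound on $m_N$.

For the upper bound, consider the scalar field $N\operatorname{tr}\Phi$. By (i) and (iii), its limiting covariance is a Fourier multiplier that lies between $(1+K_0\lambda)^{-1}(1+|\xi|^2)^{-1}$ and $\kappa^{-1}(1+|\xi|^2)^{-1}$.

Smear this field in $x_2$ with a real test function $\chi$ of unit $L^2$ norm. Let $\Gamma(t)$ be the covariance of the result as a function of the separation $t$ in $x_1$. Then
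$$
\frac{I(p)}{1+K_0\lambda}\le\hat\Gamma(p)\le\frac{I(p)}\kappa,\qquad I(p)=\int_{\mathbb R}\frac{|\hat\chi(k)|^2}{1+p^2+k^2}\,\frac{dk}{2\pi}.
$$
Since $I$ is integrable, the smeared field at $x_1=0$ exists as an $L^2$ limit of averages over $0<x_1<\delta$. It defines a vector orthogonal to $\Omega$. If $\nu$ is the spectral measure of this vector, then $\nu$ is supported in $[m_N,\infty)$ and
$$
\Gamma(t)=\int e^{-E|t|}\,d\nu(E),\qquad\hat\Gamma(p)=\int\frac{2E}{p^2+E^2}\,d\nu(E).
$$
Multiplying by $p^2$ and letting $p\to\infty$ gives $\int2E\,d\nu\le1/\kappa$. Therefore
$$
\frac{I(0)}{1+K_0\lambda}\le\hat\Gamma(0)\le\frac1{\kappa\,m_N^2}.
$$
By spreading out $\chi$, we can make $I(0)$ arbitrarily close to $1$. This gives $m_N^2\le(1+K_0\lambda)/\kappa$ and completes the proof. ∎
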